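\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1}: {\it #2}}
\DeclareMathOperator{\arsinh}{arsinh}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[The manifold of bubble trees]{The manifold of finite time bubble trees\\ for the energy critical Wave Maps equation}
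\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Wave Maps from $\R^{2+1}$ to $\mathbb{S}^2$ of co-rotation index $k=2$. For every $N\geq1$, we prove that the data of regularity $H^2\times H^1$ which blow up in finite time with exactly $N$ concentric bubbles form, locally in the data and the blow up time, a $C^1$ submanifold of codimension exactly $N-1$. This set is nonempty, smooth data are dense in it, and each of its points is a limit of data producing any smaller number of bubbles. The signs alternate and all $N$ scales obey universal laws. For $N=2$ and energy close to that of two bubbles, the hypersurface separates stable one bubble blow up from scattering.
\end{abstract}

\maketitle

\section{Introduction}

A Wave Map $\R^{2+1}\longrightarrow\mathbb{S}^2$ of co-rotation index $k=2$ is described by its polar angle $u(t,r)$, which solves
\begin{equation}\label{eq:WM}
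-u_{tt}+u_{rr}+\frac1ru_r=2\frac{\sin(2u)}{r^2}.
\end{equation}
We normalise $u(t,0)=0$, write $u[t]=(u(t),u_t(t))$, and let $T_+$ be the forward time of existence. The conserved energy and the basic static solution are
\[
E(u)=\frac12\int_0^\infty\Big(u_t^2+u_r^2+4\frac{\sin^2u}{r^2}\Big)r\,dr,\qquad Q(r)=2\arctan(r^2).
\]
By the soliton resolution theorem \cite[Theorem 1]{JL2}, a finite energy solution with $T_+<\infty$ satisfies, in the energy norm as $t\to T_+$,
\begin{equation}\label{eq:SR}
u[t]-\Big(\sum_{j=1}^N\iota_jQ(\la_j(t)r),0\Big)\longrightarrow\bu^{\mathrm{rad}},\qquad \la_1\gg\dots\gg\la_N\gg\frac1{T_+-t},
\end{equation}
for some $N\geq1$, signs $\iota_j$, and a finite energy pair $\bu^{\mathrm{rad}}$ whose first component vanishes at $r=0$.

Jendrej and Krieger \cite{JK} showed that $N=2$ occurs, with $\la_2=(T_+-t)^{-1}|\log(T_+-t)|^\beta$ for any $\beta>\frac32$. Krieger and Palacios \cite{KP} extended this to every $N$. These solutions have little more regularity than finite energy, and two questions are left open in \cite{JK}: whether bubble trees can emerge from smooth data, and whether they are unstable. We answer both by describing {\it all} regular data which lead to \eqref{eq:SR}.

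Let $\X$ be the set of finite energy data $\bu=(u_0,u_1)$ with $u_0(0)=0$ and
\[
\partial_r^2u_0,\quad r^{-1}\partial_ru_0,\quad r^{-2}u_0,\quad\partial_ru_1,\quad r^{-1}u_1\ \in L^2_{r\,dr}.
\]
It is a disjoint union of affine Hilbert spaces, indexed by $u_0(\infty)\in\pi\mathbb Z$. We call $\bu$ smooth if the corresponding maps on $\R^2$ are $C^\infty$. Let $\B_N\subset\X$ be the set of data for which $T_+<\infty$ and \eqref{eq:SR} holds with $N$ bubbles.

\begin{thm}\label{thm:Main}
For every $N\geq1$ the set $\B_N$ is nonempty. Every $\bu_*\in\B_N$ has a neighbourhood $\mathcal U\subset\X$ such that the following holds for some $T'>T_+(\bu_*)$.
\begin{itemize}
\item[(i)] The set $\mathcal M=\{\bu\in\mathcal U\cap\B_N:\ T_+(\bu)<T'\}$ is an embedded $C^1$ submanifold of codimension $N-1$, and $T_+$ is $C^1$ on it.
\item[(ii)] Smooth data which are constant outside a compact set are dense in $\mathcal M$.
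\item[(iii)] No datum in $\mathcal U$ blows up before $T'$ with more than $N$ bubbles. For each $1\leq M<N$, the point $\bu_*$ is a limit of data in $\B_M$ with $T_+<T'$.
\end{itemize}
\end{thm}

The proof also determines the dynamics on these manifolds.

\begin{thm}\label{thm:Rates}
For data in $\B_N$ we have $\iota_{j+1}=-\iota_j$, and as $t\to T=T_+$,
\[
\frac{(T-t)\la_N(t)}{|\log(T-t)|^{1/2}}\longrightarrow\sqrt{\frac2\pi},\qquad
\frac{\log\la_j(t)}{\int^t\la_{j+1}(s)\,ds}\longrightarrow\frac4{\sqrt\pi}\quad(j<N).
\]
\end{thm}

For two bubbles we can say what happens on either side of $\mathcal M$.

\begin{thm}\label{thm:Two}
If $N=2$, then $\mathcal U$ can be chosen so that $\mathcal U\setminus\mathcal M$ has two components. Data in the first blow up before $T'$ with one bubble. Data in the second satisfy $T_+>T'$. If $E(\bu_*)-2E(Q)$ is below a universal constant, the latter are forward global and scatter. Such $\bu_*$ exist.
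\end{thm}

Thus the main theorem of \cite{JK} holds for smooth solutions with $\beta=\frac12$, in which case $\log\la_1$ is asymptotic to $\frac{8\sqrt2}{3\pi}|\log(T-t)|^{3/2}$. No other value of $\beta$ is possible in $\X$.

By Theorem~\ref{thm:Main}, $\B_1$ is open, and it is dense in the set of all blow up data in $\X$. Since $\X\times\R$ is separable, $\B_N$ is a countable union of manifolds $\mathcal M$, so $\bigcup_{N\geq2}\B_N$ is meagre. As $\X$ is dense in the energy space, Baire's theorem shows that the finite energy data which blow up with at least two bubbles have empty interior. In particular {\it the solutions of \cite{JK, KP} are unstable} in the energy topology. We do not claim a manifold structure near these rough solutions, and all our perturbations are co-rotational.

\subsection{Earlier multi bubble solutions}
The closest works are \cite{JK, KP}. The leading order law for the inner scales is derived there, and our constant $\frac{16}\pi$ in it agrees with \cite{KP}. In infinite time, two bubble solutions without radiation were built by Jendrej \cite{J}, and towers of any height for $k\geq3$ by Hwang and Kim \cite{HK}. The dynamics at energy exactly $2E(Q)$ were classified by Jendrej and Lawrie \cite{JL1}. We use that result in the proof of Theorem~\ref{thm:Two}.

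\subsection{Further related work}
One bubble blow up goes back to \cite{KST, RS, RR}. Our law for $\la_N$ has the form found by Rapha\"el and Rodnianski \cite{RR} for an open set of $H^2$ data near $Q$. Jendrej, Yin and Zhao \cite{JYZ} showed that $\bu^{\mathrm{rad}}$ cannot be smooth. Theorem~\ref{thm:Two} is modelled on the threshold manifolds of \cite{KNS}.

Several of our tools are borrowed. Factorising the linearised operator to reach a repulsive potential and a Morawetz estimate is the method of \cite{RS, RR}; see also \cite{KMM}. A Morawetz functional for several bubbles appears in \cite{HK}. Our multiplier is the $r^p$ multiplier of Dafermos and Rodnianski \cite{DR}. The profile $\Gamma$ below is the first correction in \cite{JK}. Excluding a return to a multi bubble state is a theme of \cite{JL1, JL2}, and doing so by means of radiated energy is an idea from the channels of energy method \cite{DKMM}.

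\subsection{Notation and standard facts}
We put $\La=r\partial_r$ and
\[
\ip FG=\int_0^\infty FG\,\frac{dr}r,\qquad\|F\|_s=\|r^{-s}F\|_{L^2(dr/r)},\qquad\|F\|_H=\|F\|_0+\|\La F\|_0 .
\]
The energy norm is $\|u\|_H+\|u_t\|_{-1}$. With $f(u)=2\sin(2u)$, equation \eqref{eq:WM} and its linearisation read
\[
r^2u_{tt}=\NN(u):=\La^2u-f(u),\qquad r^2h_{tt}=-\LL_uh,\quad\LL_u:=-\La^2+f'(u).
\]
A prime on a function of $t$ is a time derivative. The constants in $\lesssim$ and $\sim$ depend only on $N$. {\it The symbol $o(1)$ denotes a quantity bounded by a function of the small parameter $\eps$ which tends to zero with $\eps$.} We fix a smooth cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

We use the standard Cauchy theory \cite{STZ, ShSt}; see also \cite[Section 2]{JL1}. Propagation has speed one. If $T_+<\infty$, the energy in $r\leq T_+-t$ is nonincreasing and stays above a universal positive constant. Smoothness and membership in $\X$ persist up to $T_+$, and the flow at a fixed time is a smooth local diffeomorphism of $\X$. Small data scatter, and scattering is an open condition in the energy norm. For Theorem~\ref{thm:Two} we also need the following \cite{CKLS}, \cite[Theorems 1.1 and 1.6]{JL1}: a solution with $u(t,\infty)=0$ scatters in both time directions if $E<2E(Q)$, and in at least one direction if $E=2E(Q)$.

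\section{Strategy behind the proof}

The argument has four parts.
\begin{itemize}
\item A weighted space-time estimate for the linearisation around a bubble tower. It needs only smallness in the energy norm, and so applies to every blow up solution.
\item Reduction to ordinary differential equations. Applying the estimate at the level of $u_t$, we show that suitable approximations $q_j$ of $\la_j'/\la_j$ essentially obey
\[
\boxed{q_j'=q_j^2+\iota_j\iota_{j+1}\,\omega^2\la_{j+1}^2,\qquad\omega=\frac4{\sqrt\pi}.}
\]
All bubbles collapse at time $T$ only if $q_j$ stays near the {\it unstable} branch $\omega\la_{j+1}$ for $j<N$, and $q_N$ stays near $(T-t)^{-1}$.
\item Construction of the manifold. Nearby solutions soon have incomparable inner scales, so we do not estimate their difference. We estimate the {\it linearised} flow instead, and use a covering argument. This yields $N$ conditions on the pair $(\bu,T)$, hence $N-1$ conditions on $\bu$.
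\item A no return statement. A tower which starts to come apart radiates energy, and can then no longer produce $N$ bubbles.
\end{itemize}

\section{Technical preparations: bounds for the linearisation around a bubble tower}

We use the profiles
\[
\Phi=\La Q=\frac{4r^2}{1+r^4},\quad\Gamma=\frac{r^2\Phi}4,\quad Z=\frac2\pi\La\Gamma=\frac{\Phi^2}{2\pi},\quad\tilde Z=(1+r^{-2})Z,\quad\gamma=\frac{\La\Phi}\Phi=2\cos Q .
\]
Direct computation gives $\ip{r\Phi}{r\Phi}=2\pi$, $\ip\Phi Z=1$ and
\begin{equation}\label{eq:algebra}
\LL_Q=-(\La+\gamma)(\La-\gamma),\qquad\LL_Q\Gamma=-r^2(\La+1)\Phi .
\end{equation}
A subscript $j$ on a fixed profile means evaluation at $R_j=\la_jr$. We set $\la_{N+1}=0$, $\ka_j=\la_{j+1}/\la_j$ and $\ka_0=0$.

\begin{defn}
Given signs $\iota_j$ and scales $\la_j$, put
\[
U=\sum_j\iota_jQ_j,\qquad g=u-U,\qquad g_j=\iota_j\Big(u-\pi\sum_{i<j}\iota_i\Big)-Q_j .
\]
We call $u[t]\in\X$ an {\it $\eps$-tower} if it is constant for large $r$ and
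\[
\|g\|_H+\|u_t\|_{-1}+\sum_j\ka_j<\eps,\qquad\ip{g_j}{Z_j}=0\quad(1\leq j\leq N).
\]
\end{defn}

By the implicit function theorem, the orthogonality conditions can be achieved by changing each $\la_j$ by a factor $1+O(\eps)$. They determine $\la_j$ as a smooth function of $u$. Let $p_j=\la_j'/\la_j$. Differentiating them, we find
\begin{equation}\label{eq:p}
n_jp_j=\iota_j\ip{u_t}{Z_j},\qquad n_j:=1-\ip{g_j}{\La Z_j}=1+o(1).
\end{equation}
Hence $b_j:=p_j/\la_j=-(1/\la_j)'$ satisfies $|b_j|\lesssim\|u_t\|_{-1}<\eps$. A solution which remains an $\eps$-tower can blow up only if $\la_1\to\infty$.

In this section and the next, $u$ is an $\eps$-tower on an interval $[0,t_1)$. We prove the integrated estimates for smooth solutions, for which all norms below are finite. They extend to $\X$ by approximation and Fatou's lemma.

Choose $\chi_1,\dots,\chi_N$ with $\sum\chi_j^2=1$, where the transition from $\chi_j$ to $\chi_{j+1}$ takes place on $\eps^{-1/4}\leq R_j\leq\eps^{-1/2}$ through fixed smooth functions of $\log R_j/|\log\eps|$. Then $\chi_j=1$ for $\eps^{1/2}\leq R_j\leq\eps^{-1/4}$, and
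\begin{equation}\label{eq:partition}
|\La\chi_j|+|\La^2\chi_j|+|r\partial_t\chi_j|+|\chi_jg_j|=o(1).
\end{equation}

\begin{lem}
We have
\begin{equation}\label{eq:energy}
\|g\|_H^2+\|u_t\|_{-1}^2\lesssim|E(u)-NE(Q)|+\sum_j\ka_j .
\end{equation}
If $|V-f'(u)|=o(1)$, $(\La^2-V)v=F^1+\La F^2$ and $\|v\|_{5/4}<\infty$, then
\begin{equation}\label{eq:elliptic}
\|v\|_{5/4}\lesssim\|F^1\|_{5/4}+\|F^2\|_{5/4}+\sum_j\la_j^{5/4}|\ip v{Z_j}| .
\end{equation}
\end{lem}

\begin{proof}
The solutions of $(\La-\gamma)y=F$ are $y=\Phi\,(C+\int_1^rF\Phi^{-1}\frac{dr}r)$. Hardy's inequality therefore gives
\begin{equation}\label{eq:hardy}
\|y\|_s+\|\La y\|_s\lesssim_s\|(\La-\gamma)y\|_s+|\ip yZ|,\qquad|s|<2 .
\end{equation}
Apply this with $s=0$ to each $\chi_jg$ after rescaling. By \eqref{eq:algebra} and \eqref{eq:partition},
$\|g\|_H^2\lesssim\ip{\LL_Ug}g+C\sum\ip g{Z_j}^2$.
The quantities $\ip g{Z_j}$, $\|\NN(U)\|_0$ and $E(U,0)-NE(Q)$ are $O(\sum\ka_i)$. Taylor expansion of $E$ at $U$ now yields \eqref{eq:energy}.

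In the variable $\log r$, and after conjugation by $r^{5/4}$, the operator $-\La^2+4$ is invertible from $H^1(\R)$ to $H^{-1}(\R)$. The operator $\LL_Q$ is a compact perturbation of it, with kernel spanned by $\Phi$. This proves \eqref{eq:elliptic} for one bubble and $V=f'(Q)$. In general we apply this case to $\chi_jv$ and absorb the errors by \eqref{eq:partition}.
\end{proof}

For a pair $(\eta,\zeta)$, in which $\zeta$ plays the role of $r\eta_t$, we set
\[
\xi=\zeta+(\La+\tfrac12)\eta,\qquad|(\eta,\zeta)|_s=\|\eta\|_s+\|\xi\|_s .
\]
Only the incoming derivative is measured. Pairings of $\zeta$ with smooth profiles are nevertheless controlled by this norm, after an integration by parts.

\begin{prop}\label{prop:linear}
Let $\eta,\zeta$ be smooth, and $O(\min(r^2,r^{-1}))$ together with their $\La$-derivatives. Suppose that
\[
r\eta_t=\zeta+F^1+\sum_j\alpha_j(t)\,r\Phi_j,\qquad r\zeta_t=-\LL_u\eta+F^2 .
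\]
Then $\int_0^t|(\eta,\zeta)|_{1/4}^2\lesssim|(\eta,\zeta)(0)|_{-1/4}^2+\int_0^t\mathcal F^2$, where
\begin{align*}
\mathcal F={}&\|F^1\|_{1/4}+\|\La F^1\|_{1/4}+\|F^2\|_{1/4}\\
&+\sum_j\Big(\la_j^{1/4}|\ip\eta{Z_j}|+\la_j^{5/4}|\ip\zeta{r\Phi_j}|+o(1)\la_j^{-3/4}|\alpha_j|\Big).
\end{align*}
\end{prop}

\begin{proof}
Let $\bw=(\eta,\xi)$, $\mathbf F=(F^1,F^2+(\La-\frac12)F^1)$ and $\boldsymbol\phi=(\Phi,(\La+\frac12)\Phi)$. The system becomes
\begin{equation}\label{eq:system}
r\bw_t=\mathcal A_V\bw+\mathbf F+\sum_j\alpha_jr\boldsymbol\phi_j,\qquad
\mathcal A_V=\begin{pmatrix}-\La-\frac12&1\\ \frac14-V&\La-\frac12\end{pmatrix},
\end{equation}
with $V=f'(u)$.

\step1{Repulsive potentials.} Suppose instead that $\alpha_j=0$, $1\leq V\leq9$, $\La V\leq0$ and $rV_t=o(1)$. With $a=V-\frac14$, integration by parts gives
\[
\frac d{dt}\ip{a\eta^2+\xi^2}{r^{1/2}}=\Big\langle\big(\La V+rV_t-\tfrac32a\big)\eta^2-\tfrac12\xi^2+O(|\bw||\mathbf F|),\,r^{-1/2}\Big\rangle .
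\]
Hence $\int_0^t\|\bw\|_{1/4}^2\lesssim\|\bw(0)\|_{-1/4}^2+\int_0^t\|\mathbf F\|_{1/4}^2$.

\step2{One bubble.} We first work at scale $1$. Put $c(F)=\frac1{2\pi}\ip F{r\Phi}$ and
\[
\mathcal IF=\frac1{r\Phi}\int_0^r\big(F-c(F)r\Phi\big)\Phi\,dr=-\frac1{r\Phi}\int_r^\infty\big(F-c(F)r\Phi\big)\Phi\,dr .
\]
Then $(\La+1+\gamma)\mathcal IF=F-c(F)r\Phi$ and $\mathcal I(\La+1+\gamma)=\mathrm{Id}$. Using the first formula for $r\leq1$ and the second for $r\geq1$, Hardy's inequality shows that $\mathcal I$ is bounded for $\|\cdot\|_s$ when $|s|<1$.

Let $\mathcal D$ send $(\eta,\zeta)$ to $(\tilde\eta,\tilde\zeta)=(\mathcal I\zeta,(\La-\gamma)\eta)$. In the variables $\bw$ it contains no derivatives:
\begin{equation}\label{eq:darboux}
y=\mathcal I\big(\xi+(\gamma+\tfrac12)\eta\big),\qquad\tilde\eta=y-\eta,\qquad\tilde\xi=\xi-c\,r\Phi-(\gamma+\tfrac12)y,
\end{equation}
where $c=c(\zeta)=c(\xi+(\gamma+\frac12)\eta)$. So $\mathcal D$ is bounded for $\|\cdot\|_s$, $|s|<1$. We have $(\La-\gamma)y=\tilde\xi-(\gamma+\frac12)\tilde\eta$, and \eqref{eq:hardy} gives
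\begin{equation}\label{eq:inverse}
\|\bw\|_{1/4}\lesssim\|\mathcal D\bw\|_{1/4}+|\ip\eta Z|+|\ip\zeta{r\Phi}| .
\end{equation}
Set $\tilde V=5+2\gamma$. From \eqref{eq:algebra} and the identities
\[
(\La-1-\gamma)(\La+1+\gamma)=\La^2-\tilde V,\qquad(\La-1-\gamma)(r\Phi)=0,
\]
we obtain $\mathcal D\,r^{-1}\mathcal A_{f'(Q)}=r^{-1}\mathcal A_{\tilde V}\mathcal D$. Also $\mathcal D\boldsymbol\phi=0$.

Let $\mathcal D_\la$ be the same map at scale $\la$. Differentiate $(\La+1+\gamma)y+c\,r\Phi=\xi+(\gamma+\frac12)\eta$ in $\la$ at $\la=1$, with $\bw$ fixed. We find $\partial_\la y=\mathcal IH$ and $\partial_\la c=c(H)$, where $H=\Phi^2\tilde\eta-c\,r\La\Phi$. Since $\|H\|_{-3/4}\lesssim\|\bw\|_{1/4}$, formula \eqref{eq:darboux} gives
$\|r(\partial_\la\mathcal D_\la)\bw\|_{1/4}\lesssim\|\bw\|_{1/4}$ at $\la=1$.

Now let $\bw$ solve \eqref{eq:system} with $V=f'(Q_j)$ and only the coefficient $\alpha_j$ present. Then $\tilde\bw=\mathcal D_{\la_j}\bw$ solves $r\tilde\bw_t=\mathcal A_{\tilde V_j}\tilde\bw+\tilde{\mathbf F}$, where
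\[
\tilde{\mathbf F}=r\mathcal D_{\la_j}(r^{-1}\mathbf F)+r(\partial_t\mathcal D_{\la_j})\bw,\qquad
\|\tilde{\mathbf F}\|_{1/4}\lesssim\|\mathbf F\|_{1/4}+|b_j|\,\|\bw\|_{1/4}.
\]
Since $\La\tilde V=-2\Phi^2$, Step 1 applies to $\tilde\bw$. Together with \eqref{eq:inverse}, this proves the estimate for one bubble, with no contribution from $\alpha_j$.

\step3{Several bubbles.} By \eqref{eq:partition}, $\chi_j\bw$ solves the system of Step 2 with source $\chi_j\mathbf F$, up to an error of norm
$o(1)(\|\bw\|_{1/4}+\sum_i\la_i^{-3/4}|\alpha_i|)$.
Replacing $\bw$ by $\chi_j\bw$ changes the two weighted pairings of index $j$ in $\mathcal F$ by $o(1)\|\bw\|_{1/4}$. We sum over $j$ and absorb.
\end{proof}

\section{The mechanism governing the scales}

Define
\[
q_j=\frac2\pi\iota_j\ip{u_t}{\Gamma_j},\qquad m_j=|q_j|+\la_{j+1}\lesssim\eps\la_j .
\]
We measure the remainder by a frequency $\nu$, given by
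\[
\nu^{5/4}=\|g\|_{5/4}+\|g_t\|_{1/4}+\sum_j\la_j^{5/4}\ka_j^2,\qquad\nu_j=\min(\nu,\sqrt\eps\la_j).
\]

\begin{lem}
We have
\begin{gather}
|p_j-q_j|\lesssim\ip{|\partial_tg_j|}{\Gamma_j}=o(1)(\la_{j+1}+\nu_j),\label{eq:R1}\\
q_j'=q_j^2+\iota_j\iota_{j+1}\omega^2\la_{j+1}^2+o(1)(m_j^2+\nu_j^2).\label{eq:R2}
\end{gather}
\end{lem}

\begin{proof}
By interpolation, $\|g\|_1\leq\|g\|_0^{1/5}\|g\|_{5/4}^{4/5}$ and $\ip{|g_t|}1\lesssim\|g_t\|_{-1}^{1/5}\|g_t\|_{1/4}^{4/5}$. Also $(\ka_{j-1}\la_j)^{5/4}=\ka_{j-1}^{5/2}\la_{j-1}^{5/4}$. Combining these with the trivial bounds $O(\eps\la_j)$, we get
\begin{equation}\label{eq:nu}
\|\min(\la_j,r^{-1})g\|_0+\ip{|g_t|}{\Gamma_j}+\ka_{j-1}\la_j=o(1)\nu_j .
\end{equation}
Let $\mathcal R(a,g)=f(a+g)-f(a)-f'(a)g$. From $\LL_Q\Phi=0$ and \eqref{eq:p} we have the exact identities
\begin{equation}\label{eq:exact}
q_j-p_j=\frac2\pi\ip{\partial_tg_j}{\Gamma_j},\qquad q_j'=n_jp_j^2-\frac{\la_j^2}{2\pi}\ip{\mathcal R(Q_j,g_j)}{\Phi_j}.
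\end{equation}
Here $\partial_tg_j=\iota_jg_t+\sum_{i\neq j}\pm p_i\Phi_i$ and $\ip{\Phi_i}{\Gamma_j}\lesssim\min(1,\la_j^2/\la_i^2)$. This proves \eqref{eq:R1}.

Write $g_j=\pm Q_{j+1}+e$, where $\pm$ is the sign $\iota_j\iota_{j+1}$ and $Q_{N+1}=0$. By \eqref{eq:nu}, $\la_j^2\ip{e^2}{\Phi_j}=o(1)(\la_{j+1}^2+\nu_j^2)$, while $\la_j^2\ip{Q_{j+1}^2}{\Phi_j}\lesssim\la_{j+1}^2$. Dropping $e$ changes $\mathcal R$ by $O(Q_{j+1}|e|+e^2)$, which is therefore an admissible error. By dominated convergence in the variable $R_{j+1}$,
\[
\la_j^2\ip{\mathcal R(Q_j,\pm Q_{j+1})}{\Phi_j}=\pm4\la_{j+1}^2\big(\ip{f(Q)-4Q}{r^{-2}}+o(1)\big).
\]
Since $f(Q)=\La^2Q$, the last pairing equals $[r^{-2}(\La Q+2Q)]_0^\infty=-8$. This gives \eqref{eq:R2}.
\end{proof}

To control $\nu$ we refine the profile. Put $S=\Gamma-\ip\Gamma Z\Phi$, $P_j=Q_j+b_j^2S_j$, $W=\sum\iota_jP_j$, and
\begin{gather*}
v=u-W,\qquad\eta=u_t-\sum_j\iota_jp_j\La P_j,\qquad r\zeta=\NN(u)-\NN(W),\\
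D=|(\eta,\zeta)|_{1/4},\qquad G=\|v\|_{5/4},\qquad\Sigma=\sum_j\la_j^{5/4}(b_j^4+\ka_j^2).
\end{gather*}
The data enter through $K(u[t])=|(u_t,ru_{tt})|_{-1/4}^2$. This is finite and continuous on the subspace $\X_L\subset\X$ of data which are constant for $r\geq L$.

\begin{lem}\label{lem:remainder}
We have $\la_j^{1/4}|b_j'|\lesssim D+G+\Sigma$ and
\begin{equation}\label{eq:remainder}
\int_0^t(D+G)^2\lesssim K(u[0])+\sum_j(\la_j^{3/2}\ka_j^4)(0)+\int_0^t\Sigma^2 .
\end{equation}
\end{lem}

\begin{proof}
\step1{The error of the profile.} By \eqref{eq:algebra},
\begin{equation}\label{eq:Ej}
\mathcal E_j:=\NN(P_j)-p_j^2r^2(\La+\La^2)P_j=-b_j^4\Psi_j+O(b_j^6|S_j|^3),
\end{equation}
where $\Psi=r^2(\La+\La^2)S+\frac12f''(Q)S^2$. Moreover $|\mathcal E_j|+|\La\mathcal E_j|\lesssim b_j^4\min(1,R_j^2)$.

Let $s_j=\Phi_j+b_j^2\min(1,R_j^2)$. The interaction $f(W)-\sum\iota_jf(P_j)$ and its $\La$-derivative are bounded by
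\[
C\sum_{i<j}s_is_j\lesssim\sum_i\big(\ka_i^2\min(1,R_i^2)+b_i^2\min(1,\ka_i^2R_i^2)\big).
\]
As $b_i^2\ka_i^{5/4}\leq b_i^4+\ka_i^2$, the total error $\mathcal E=\NN(W)-\sum\iota_jp_j^2r^2(\La+\La^2)P_j$ obeys $\|\mathcal E\|_{5/4}+\|\La\mathcal E\|_{5/4}\lesssim\Sigma$. The same pointwise bounds give
\begin{equation}\label{eq:compare}
|(\eta,\zeta)-(u_t,ru_{tt})|_{-1/4}\lesssim\sum_j\big(\la_j^{-1/4}|p_j|+\la_j^{3/4}\ka_j^2\big).
\end{equation}
Note that $\la_j^{-1/4}|p_j|\lesssim\|u_t\|_{-1/4}$ by \eqref{eq:p}.

\step2{Bounds near one bubble.} Let $v_j=g_j-b_j^2S_j$ and $\eta_j=\iota_ju_t-p_j\La P_j$. Then
\begin{equation}\label{eq:tails}
|v_j-\iota_jv|\lesssim\ka_j^2R_j^2+\min(1,\ka_{j-1}^2R_j^{-2})+\sum_{i<j}b_i^2,\qquad|\eta_j-\iota_j\eta|\lesssim\sum_{i\neq j}|p_i|\Phi_i .
\end{equation}
Since $\la_j^{5/4}(\ka_{j-1}^{3/4}+\sum_{i<j}b_i^2)\lesssim\Sigma$, it follows that
\begin{equation}\label{eq:cross}
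\la_j^{5/4}\ip{|v_j-\iota_jv|}{\tilde Z_j}+\la_j^{1/4}\ip{|\eta_j-\iota_j\eta|}{Z_j}\lesssim\Sigma .
\end{equation}
We have $\partial_tv_j=\eta_j-2b_jb_j'S_j$ and
\begin{equation}\label{eq:local}
r^2\partial_t\eta_j=\NN(P_j+v_j)-\NN(P_j)+\mathcal E_j-\la_jb_j'r^2(\Phi_j+3b_j^2\La S_j).
\end{equation}
Differentiating $\ip{v_j}{Z_j}=0$ gives $\ip{\eta_j}{Z_j}=-p_j\ip{v_j}{\La Z_j}$. Differentiating again, and using \eqref{eq:local} and $p_j'=\la_jb_j'+p_j^2$, gives
\[
\la_j|b_j'|\lesssim\la_j^2\big(\ip{|v_j|}{\tilde Z_j}+b_j^4\big)+|p_j|\ip{|\eta_j|}{Z_j}.
\]
With \eqref{eq:cross}, we obtain the bound for $b_j'$, as well as
\[
\la_j^{5/4}|\ip v{Z_j}|\lesssim\Sigma,\qquad\la_j^{1/4}|\ip\eta{Z_j}|\lesssim o(1)G+\Sigma .
\]

\step3{The elliptic bound.} With $V=\int_0^1f'(W+sv)\,ds$ we have
\[
(\La^2-V)v=r\zeta=r\xi-(\La-\tfrac12)(r\eta).
\]
So $G\lesssim D+\Sigma$ by \eqref{eq:elliptic}. Furthermore,
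$\ip\zeta{r\Phi_j}=\ip v{(f'(Q_j)-V)\Phi_j}=o(1)\la_j^{-5/4}G$.

\step4{The wave bound.} The pair $(\eta,\zeta)$ solves the system of Proposition~\ref{prop:linear} with $\alpha_j=-\iota_j\la_jb_j'$ and
\begin{align*}
F^1&=r^{-1}\mathcal E-3\sum\iota_j\la_jb_j'b_j^2\,r\La S_j,\\
F^2&=\big(f'(W)-f'(u)\big)\sum\iota_jp_j\La P_j+2\sum\iota_jb_jb_j'\LL_WS_j .
\end{align*}
Since $|rp_j\La P_j|\lesssim\eps$, the preceding steps show that $\mathcal F\lesssim\Sigma+o(1)D$. We conclude by Proposition~\ref{prop:linear} and \eqref{eq:compare}.
\end{proof}

The estimates now close. Define
\[
Y_0=K(u[0])+\sum_j(\la_j^{-3/2}m_j^3)(0),\qquad Y(t)=Y_0+\int_0^t\sum_j\la_j^{-3/2}m_j^4 .
\]

\begin{prop}
For $0\leq t<t_1$ we have
\begin{gather}
\int_0^t\big((D+G)^2+\nu^{5/2}\big)\lesssim Y(t)\sim Y_0+\sum_j(\la_j^{-3/2}m_j^3)(t),\label{eq:Y}\\
Y(t)\lesssim Y_0+\eps^{3/2}(t_1-t)^{-3/2}.\label{eq:universal}
\end{gather}
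\end{prop}

\begin{proof}
By the definitions and \eqref{eq:R1},
\begin{equation}\label{eq:nubound}
\nu^{5/2}\lesssim(D+G)^2+\sum_j\la_j^{5/2}(b_j^4+\ka_j^4),\qquad\la_j^{5/2}(b_j^4+\ka_j^4)\lesssim\la_j^{-3/2}(m_j^4+\nu_j^4).
\end{equation}
Since $\la_j^{-3/2}\nu_j^4=o(1)\nu^{5/2}$, the first inequality in \eqref{eq:Y} follows from \eqref{eq:remainder}.

Next, \eqref{eq:R1}, \eqref{eq:R2} and $|\la_{j+1}'|\lesssim\eps\la_{j+1}^2$ yield
\[
\Big(\la_j^{-3/2}\big(q_j^3+6\iota_j\iota_{j+1}\omega^2\la_{j+1}^2q_j\big)\Big)'=\la_j^{-3/2}\Big(\tfrac32q_j^4+6\omega^4\la_{j+1}^4+o(1)(m_j^4+\nu_j^4)\Big).
\]
Summing and integrating gives the upper bound for $Y$ in \eqref{eq:Y}. The lower bound follows from $|(\la_j^{-3/2}m_j^3)'|\lesssim Y'+\nu^{5/2}$.

Once $Y$ exceeds a large multiple of $Y_0$, at each time some $j$ satisfies $Y\lesssim\la_j^{-3/2}m_j^3\lesssim(\eps m_j)^{3/2}$. Then $Y'\gtrsim m_jY\gtrsim\eps^{-1}Y^{5/3}$. As $Y$ is finite on $[0,t_1)$, we get \eqref{eq:universal}.
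\end{proof}

Given a time $T$, we introduce
\[
\mu_j=\omega\la_{j+1}\quad(j<N),\qquad\mu_N=\frac1{T-t},\qquad x_j=\frac{q_j}{\mu_j}.
\]
Let $\mathcal P_j(x)=x^2+\iota_j\iota_{j+1}$ for $j<N$, and $\mathcal P_N(x)=x^2-x$.

\begin{lem}\label{lem:ode}
Fix $j$ and an interval on which $Y\leq\sqrt\eps(|q_j|+\mu_j)^{3/2}$. Put $d\tau=\mu_j(1+x_j^2)^{1/2}dt$. Then
\begin{equation}\label{eq:ode}
\frac d{d\tau}\arsinh x_j=\frac{\mathcal P_j(x_j)}{1+x_j^2}+e_1,\qquad\frac d{d\tau}\log\la_j=\frac{x_j}{(1+x_j^2)^{1/2}}+e_2,
\end{equation}
where $\int_{\tau_1}^{\tau_2}(|e_1|+|e_2|)\,d\tau=o(1)(1+\tau_2-\tau_1)$. For $0<\theta<\frac14$ and $\eps$ small in terms of $\theta$, this has the following consequences.
\begin{itemize}
\item[(a)] If $x_j\geq1+\theta$ at some time, then from that time on $x_j\geq1+\frac\theta2$ and $\int\mu_j\,dt\leq C(\theta)$. The latter bound also holds whenever $\mathcal P_j=x^2+1$.
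\item[(b)] If $\mathcal P_j\neq x^2+1$ and $x_j\leq1-\theta$ at some time, then $x_j\leq1-\frac\theta2$ from that time on. If in addition $\tau\to\infty$, then $\la_j/\mu_j\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $m=d\tau/dt$. By \eqref{eq:R1} and \eqref{eq:R2}, the errors are $o(1)(1+\nu^2/m^2)$, and $|m'|\lesssim m^2+\nu^{5/2}m^{-1/2}$. The function $\psi=m^{-3/2}\int_0^t\nu^{5/2}$ is $O(\sqrt\eps)$ by hypothesis. Hence $\psi'\geq\frac12\nu^{5/2}m^{-3/2}-m$, and so $\nu^2/m\leq3m+2\psi'$. Integrating proves the error bound.

In case (a), $\arsinh x_j$ grows at a rate at least $c(\theta)>0$, up to an additive $o(1)$. We then use $\mu_j\,dt=(1+x_j^2)^{-1/2}d\tau$. In case (b), the sign of $\mathcal P_j$ prevents $x_j$ from returning to $1-\frac\theta2$. It also forces eventually $x_j\leq-\frac12$ if $j<N$, and $x_N\leq\frac12$. Since $\mu_j'=o(1)\mu_j^2$ for $j<N$ and $\mu_N'=\mu_N^2$, the function $\log(\la_j/\mu_j)$ then decreases linearly in $\tau$.
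\end{proof}

\section{Details on the blow up rates}\label{sec:rates}

\begin{lem}\label{lem:branch}
Let $u$ be an $\eps$-tower on $[0,T)$ with $\la_N\to\infty$. Then the signs alternate, and $|x_j-1|=o(1)$ for all $j$ at all times such that $Y_0\leq\eps(T-t)^{-3/2}$.
\end{lem}

\begin{proof}
Since $|(1/\la_N)'|\lesssim\eps$, we have $\mu_N\leq\mu_j\leq\la_j$. In particular $\int^T\mu_j=\infty$. At the times in question $Y\lesssim\eps\mu_N^{3/2}$ by \eqref{eq:universal}. So Lemma~\ref{lem:ode} applies to every $j$, and both (a) and (b) are excluded.
\end{proof}

Now let $u$ have data in $\B_N$ and blow up time $T$. With $\ell=\sum\iota_j$, define the truncation
\[
\Pi_\sigma(u_0,u_1)=\big(\ell\pi+\chi(r/4\sigma)(u_0-\ell\pi),\ \chi(r/4\sigma)u_1\big).
\]
The solution with data $\Pi_\sigma u[T-\sigma]$ at time $T-\sigma$ agrees with $u$ for $r\leq3\sigma$ and $T-\sigma\leq t<T$. By \eqref{eq:SR}, its energy tends to $NE(Q)$ as $\sigma\to0$, and its energy in $r\geq T-t$ tends to zero uniformly. So for any $\eps$ it is an $\eps$-tower on $[T-\sigma,T)$, provided $\sigma$ is small. The ratios of its scales to those in \eqref{eq:SR} tend to $1$ as $t\to T$.

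\begin{proof}[Proof of Theorem~\ref{thm:Rates}]
We work with a truncated solution. It suffices to obtain the limits up to errors which vanish with $\eps$. Lemma~\ref{lem:branch} and \eqref{eq:ode} give the signs, and $\log\la_j=(1+o(1))\int^t\mu_j$ for $t$ near $T$. This is the law for $j<N$. As $|(\log\la_{j+1})'|=o(1)\mu_j$, we also get
\begin{equation}\label{eq:crude}
\la_j\geq\la_{j+1}^{10}\quad(j<N),\qquad\la_N=(T-t)^{-1+o(1)}.
\end{equation}
It remains to treat $\la=\la_N$. Put $b=b_N$, $ds=\la\,dt$ and $\GG=\la^{-5/4}(D+G+\Sigma)$. Then $(\log\la)_s=b$ and $b^4+|b_s|\lesssim\GG$.

\step1{$\GG$ has size $b^4$ on average.} Let $A=\sum_{j<N}\la_j^{5/2}(b_j^4+\ka_j^4)$. By \eqref{eq:nubound}, $\nu\lesssim((D+G)^2+A)^{2/5}+\la_N$. Since $\la_N\leq m_j$ for $j<N$, the second part of \eqref{eq:nubound} gives
\[
A\lesssim\sum_{j<N}\la_j^{-3/2}m_j^4+o(1)(D+G)^2 .
\]
The sum is bounded by \eqref{eq:crude}. Thus \eqref{eq:remainder} implies, with $C$ depending on the solution,
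\[
\mathcal Y:=\int^s\la^{3/2}\GG^2\,ds\lesssim C+\int^s\la^{3/2}b^8\,ds .
\]
If $\mathcal Y$ were bounded, then $(\la^{-11/16})'\in L^8_t$, whence $\la\gtrsim_u(T-t)^{-14/11}$. This contradicts \eqref{eq:crude}, so $\mathcal Y\to\infty$. From
$(\la^{3/2}b^7)_s=\la^{3/2}(\frac32b^8+O(b^2\GG^2))$
we infer that eventually $b>0$ and $\mathcal Y\sim\la^{3/2}b^7$. Therefore
\begin{equation}\label{eq:average}
\int^s\frac\GG{b^3}\,ds\leq\int^s\frac{\GG^2}{b^7}\,ds\lesssim\log\mathcal Y\lesssim\log\la .
\end{equation}

\step2{The identity $\ip\Psi\Phi=2$.} We have $f''(Q)\Phi^2=-\LL_Q\La\Phi$, and $\La+1$ is antisymmetric on $L^2_{r\,dr}$. With \eqref{eq:algebra}, this shows that $\ip\Psi\Phi$ is unchanged when a multiple of $\Phi$ is added to $S$. So we may take $S=\Gamma$. Using $\La\Gamma=4\Gamma(1-\Gamma)=\Phi^2/4$ and $f''(Q)\Phi=-2\La(\Phi^2)$, we find
\[
\ip\Psi\Phi=\int_0^1\big(4\Gamma(5-8\Gamma)-16\Gamma^2(1-2\Gamma)\big)\,d\Gamma=-\frac23+\frac83=2 .
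\]

\step3{The law for $b$.} Fix a large $L$, and let $\varphi=\chi(r/L)\Phi$ and $J=\la\ip{\eta_N}{r^2\varphi_N}$. By \eqref{eq:cross}, $|J|\leq C_L\GG$. Pair \eqref{eq:local} with $\varphi_N$. Since $\LL_Q\varphi$ is $O(L^{-2})$ and supported in $[L,2L]$, the term $\ip{v_N}{\LL_{Q_N}\varphi_N}$ is $O(L^{-3/4}\GG)$. By \eqref{eq:tails}, $\ip{(b^2+|v_N|)|v_N|}{\varphi_N}\leq C_Lo(1)\GG$. With \eqref{eq:Ej} and Step 2 we get
\[
J_s+2\pi b_s+2b^4=O\big(L^{-3/4}+C_Lo(1)\big)\,\GG .
\]
In particular $|(\la^{3/2}J^2)_s|\leq C_L\mathcal Y_s$, so eventually $J^2\leq C_Lb^7$. Divide the equation by $b^3$ and integrate, treating $J_s/b^3$ by parts. The boundary term $J/b^3$ is bounded, and $|Jb_s|b^{-4}\leq C_Lo(1)\GG^2b^{-7}$. By \eqref{eq:average},
\[
\pi b^{-2}=\big(2+O(L^{-3/4}+C_Lo(1))\big)\log\la .
\]
We take $L$ large and then $\eps$ small. The result follows from \eqref{eq:crude} and $1/\la=\int_t^Tb\,dt$.
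\end{proof}

\section{Preparations for the construction: trapped solutions and their linearisation}

From now on $\eps$ is a small fixed number, and $\delta$ is small in terms of $\eps$. We write $x=(x_1,\dots,x_N)$ and $\mathbf 1=(1,\dots,1)$, and use the maximum norm on $\R^N$.

\begin{defn}
A pair $(\bu,T)$ is {\it $\delta$-prepared} if $\bu$ is a $\delta$-tower with alternating signs and, at $t=0$,
\[
\ka_j<\delta(T\la_{j+1})^{-4}\quad(j<N),\qquad K(\bu)<\delta T^{-3/2},\qquad|x-\mathbf 1|<\tfrac14 .
\]
Its solution is {\it trapped} on an initial subinterval of $[0,T)$ if it is an $\eps$-tower with $|x-\mathbf 1|<\frac14$ there.
\end{defn}

For such a pair $T\la_N\gtrsim\delta^{-1}$, $Y_0\lesssim\delta T^{-3/2}$ and $|E(\bu)-NE(Q)|\lesssim\delta$. Being prepared is an open condition in $\X_L\times\R$.

\begin{lem}\label{lem:entry}
For every $\delta_0>0$ there are $\delta_0$-prepared pairs. If $u$ has data in $\B_N$, then $(\Pi_\sigma u[T_+-\sigma],\sigma)$ is $\delta_0$-prepared for a sequence of $\sigma\to0$.
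\end{lem}

\begin{proof}
Fix from now on $\varphi\in C_c^\infty(0,\infty)$ with $\frac2\pi\ip\varphi\Gamma=1$. Take $T=1$, let $u_0$ be $U$ truncated at a large radius, and let $u_1=\sum\iota_j\mu_j\varphi_j$. Choose $\la_N,\la_{N-1},\dots,\la_1$ successively very large. Then $x$ is close to $\mathbf 1$, and $K^{1/2}\lesssim\sum(\la_j^{-1/4}\mu_j+\la_j^{3/4}\ka_j^2)$ is small.

For the second claim, apply Section~\ref{sec:rates} with an arbitrarily small value of $\eps$. By \eqref{eq:Y} and \eqref{eq:universal}, there are times $T_+-\sigma\to T_+$ at which $D^2+\nu^{5/2}=o(1)\sigma^{-5/2}$. There $|p_j|\lesssim\mu_j$. By \eqref{eq:compare} and \eqref{eq:crude}, the contribution of $r\leq8\sigma$ to $K^{1/2}$ is at most
\[
C\sigma^{1/2}D+C\sum_j\big(\la_j^{-1/4}\mu_j+\la_j^{3/4}\ka_j^2\big)=o(1)\sigma^{-3/4}.
\]
Applying $\Pi_\sigma$ adds $\sigma^{-3/4}$ times the energy norm on $r\sim\sigma$, which is $o(1)$. It changes $\log\la_j$ by $O((\sigma\la_j)^{-4})$, and hence $q_j$ by $o(1)\sigma^{-1}$. The remaining conditions follow from Lemma~\ref{lem:branch} and \eqref{eq:crude}.
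\end{proof}

\begin{lem}\label{lem:trap}
Let $(\bu,T)$ be $\delta$-prepared. Before time $T$, its solution exists and stays trapped until $|x-\mathbf 1|$ reaches $\frac14$. While it is trapped,
\begin{gather}
\ka_j\leq\eps(\mu_N/\la_{j+1})^4\quad(j<N),\qquad Y\lesssim\eps\mu_N^{3/2},\label{eq:separation}\\
|x(t)-\mathbf 1|\leq|x(t_1)-\mathbf 1|+o(1)\qquad(t\leq t_1).\label{eq:backward}
\end{gather}
If it is trapped on $[0,T)$, then $|x-\mathbf 1|=o(1)$ throughout, $\bu\in\B_N$ and $T_+=T$.
\end{lem}

\begin{proof}
For a trapped solution $\mu_N\leq\mu_j\sim m_j\lesssim\eps\la_j$. Assume the first bound in \eqref{eq:separation}. The second then follows from \eqref{eq:Y}, so \eqref{eq:ode} holds for all $j$. It shows that $\log(\ka_j\la_{j+1}^4\mu_N^{-4})$ decreases, up to an additive $o(1)$. So the assumed bound holds with $2\delta$ in place of $\eps$, and by \eqref{eq:energy} the solution is a $C\sqrt\delta$-tower. This closes the bootstrap.

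By \eqref{eq:ode}, the scales $\la_N,\dots,\la_1$ are successively seen to be bounded as long as $t$ stays away from $T$. Hence there is no earlier blow up. On $[\frac34,\frac54]$ we have $\mathcal P_j(x)/(x-1)\geq\frac34$. Integrating \eqref{eq:ode} backwards therefore gives
\[
|x_j(t)-1|\leq e^{-c\int_t^{t_1}\mu_j}|x_j(t_1)-1|+o(1).
\]
This proves \eqref{eq:backward}. If the solution is trapped on $[0,T)$, we let $t_1\to T$. In that case $\la_N\geq\mu_N\to\infty$, and the energy which concentrates is $NE(Q)+o(1)$. So \eqref{eq:SR} holds with $N$ bubbles.
\end{proof}

Let $h$ be a compactly supported finite energy solution of $r^2h_{tt}=-\LL_uh$. A dot denotes the derivative of a functional of $u[t]$ in the direction $h[t]$, with $T$ fixed. For the rest of this section we set
\[
a_j=\frac{\dot\la_j}{\la_j},\qquad\eta=\dot g=h-\sum_j\iota_ja_j\Phi_j,\qquad\zeta=rh_t,\qquad w_j=\la_j^{-3/4}\mu_j^{1/2}.
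\]
By \eqref{eq:separation}, $w_j=o(1)w_{j+1}$ and $w_N\leq(T-t)^{1/4}$.

\begin{prop}\label{prop:bvp}
Let $u$ be trapped on $[0,t_1]$, and put $d_0=|(\eta,\zeta)(0)|_{-1/4}$. For $\theta\in\{0,\frac14\}$,
\begin{align*}
&\sup_{[0,t_1]}\,(T-t)^\theta\sum_jw_j\big(|a_j|+|\dot x_j|\big)\\
&\qquad\lesssim T^\theta\Big(d_0+\sum_j(w_j|a_j|)(0)\Big)+(T-t_1)^\theta\sum_j(w_j|\dot x_j|)(t_1).
\end{align*}
\end{prop}

\begin{proof}
By approximation we may assume that $u$ and $h$ are smooth. Let $\rho_j=\mu_j+\nu_j$, so that $|p_j|\lesssim\rho_j\lesssim\sqrt\eps\la_j$ and $|q_j'|\lesssim\rho_j^2$. Put
\[
d=|(\eta,\zeta)|_{1/4},\qquad\TT_0=\sum_j\la_j^{-3/4}\big(\rho_j|a_j|+|\dot q_j|\big),\qquad\TT=d+\TT_0 .
\]

\step1{Preliminary bounds.} We have $|g_j|\lesssim|g|+(\ka_jR_j)^{3/2}+\min(1,\ka_{j-1}^2R_j^{-2})$. So \eqref{eq:nu} implies
\begin{equation}\label{eq:background}
\|g_j\Phi_j\|_{\pm1/4}=o(1)\la_j^{-1\pm1/4}\rho_j,\qquad\la_j^2\ip{g_j^2}{\tilde Z_j}=o(1)\rho_j^2 .
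\end{equation}
For $i\neq j$, let $\la$ be the smaller of $\la_i,\la_j$ and let $\ka<1$ be their ratio. Then $\ip{\Phi_i}{\Phi_j}\lesssim\ka^{3/2}$, $\la_i^{3/4}\la_j^{5/4}\leq\ka^{-5/4}\la^2$ and $\mu_i\mu_j\gtrsim\la\mu_N$. Since $\ka^{1/4}\la/\mu_N=o(1)$ by \eqref{eq:separation},
\begin{equation}\label{eq:lincross}
|a_i|\ip{\Phi_i}{\Phi_j}=o(1)\mu_j\la_j^{-5/4}\TT .
\end{equation}
Now $\dot g_j=\iota_j\eta+\sum_{i\neq j}\pm a_i\Phi_i$. Varying the orthogonality condition, the definition of $q_j$, and \eqref{eq:p}, we get
\begin{gather*}
\ip{\dot g_j}{Z_j}=-a_j\ip{g_j}{\La Z_j},\qquad\dot q_j=\frac{\iota_j\la_j^2}{2\pi}\ip\zeta{r\Phi_j}+a_jn_jp_j,\\
n_ja_j'+\dot n_jp_j=\iota_j\ip\zeta{r^{-1}Z_j}+\iota_ja_j\ip{u_t}{\La Z_j}.
\end{gather*}
Here $|\ip{u_t}{\La Z_j}|\lesssim\rho_j$ by \eqref{eq:R1}. With \eqref{eq:background} and \eqref{eq:lincross} we deduce
\begin{equation}\label{eq:linlocal}
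\begin{gathered}
\la_j^{1/4}|\ip\eta{Z_j}|=o(1)\TT,\qquad\la_j^{5/4}|\ip\zeta{r\Phi_j}|\lesssim\TT_0,\\
\la_j^{1/4}|\dot n_j|+\la_j^{-3/4}|a_j'|\lesssim\TT .
\end{gathered}
\end{equation}

\step2{The radiation.} We apply Proposition~\ref{prop:linear} with $\alpha_j=-\iota_ja_j'$ and
\[
F^1=-\sum\iota_ja_jp_j\,r\La\Phi_j,\qquad F^2=-\sum\iota_ja_j\big(f'(u)-f'(Q_j)\big)\Phi_j .
\]
By Step 1, $\mathcal F\lesssim\TT_0+o(1)\TT$. Hence, for $t\leq t_1$,
\begin{equation}\label{eq:linrad}
\int_0^t\TT^2\lesssim d_0^2+\int_0^t\TT_0^2 .
\end{equation}

\step3{The linearised modulation equations.} We vary the second identity in \eqref{eq:exact}. The variation of $\la_j^2\Phi_j$ is $O(|a_j|\la_j^2\tilde Z_j)$, and $|\mathcal R|+|\partial_a\mathcal R|\lesssim g_j^2$. So the variation of the last term is bounded by
\[
C\la_j^2\big(|a_j|\ip{g_j^2}{\tilde Z_j}+\ip{|g_j\dot g_j|}{\Phi_j}\big)=o(1)\rho_j\la_j^{3/4}\TT,
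\]
where we used \eqref{eq:background} and \eqref{eq:lincross}. Since $n_jp_j-q_j=o(1)\rho_j$, \eqref{eq:linlocal} gives
\begin{equation}\label{eq:linq}
\dot q_j'=2q_ja_j'+o(1)\rho_j\la_j^{3/4}\TT .
\end{equation}

Next we vary the first identity in \eqref{eq:exact}:
\[
\dot q_j-a_j'=\frac2\pi\ip{\partial_t\dot g_j}{\Gamma_j}+a_j\ip{\partial_tg_j}{Z_j}=\frac2\pi\iota_j\ip{\eta_t}{\Gamma_j}+o(1)\la_j^{3/4}\TT .
\]
Here we used \eqref{eq:R1}, $|\partial_t(a_i\Phi_i)|\lesssim\la_i^{3/4}\TT\Phi_i$, and $\ip{\Phi_i}{\Gamma_j}\lesssim\min(1,\la_j^2/\la_i^2)$.

The remaining pairing is essentially a time derivative. Let $k_j=\frac2\pi\iota_j\ip\eta{\chi(\eps R_j)\Gamma_j}$. Then $|k_j|\lesssim(\eps\la_j)^{-1/4}d$, so $\rho_j|k_j|=o(1)\la_j^{3/4}\TT$. The term in $k_j'$ where the derivative falls on the test function obeys the same bound. Moreover $\|r\eta_t-\zeta\|_{1/4}\lesssim\TT$, whence
$|\ip{\eta_t}{(1-\chi(\eps R_j))\Gamma_j}|\lesssim(\eps\la_j)^{3/4}\TT$.
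With $\Omega_j=\dot q_j+2q_jk_j$ and \eqref{eq:linq}, we conclude that
\begin{equation}\label{eq:linode}
(a_j+k_j)'=\Omega_j+o(1)\la_j^{3/4}\TT,\qquad\Omega_j'=2q_j\Omega_j+o(1)\rho_j\la_j^{3/4}\TT .
\end{equation}

\step4{Stable and unstable variables.} Set $A_j=w_j(a_j+k_j)$ and $B_j=w_j\Omega_j/\mu_j$. By \eqref{eq:linode} and \eqref{eq:R1},
\begin{align*}
A_j'&=\Big(\frac{\mu_j'}{2\mu_j}-\frac34q_j\Big)A_j+\mu_jB_j+o(1)\mu_j^{1/2}\TT,\\
B_j'&=\Big(\frac54q_j-\frac{\mu_j'}{2\mu_j}\Big)B_j+o(1)\rho_j\mu_j^{-1/2}\TT .
\end{align*}
As $q_j\geq\frac34\mu_j$ and $|\mu_j'|\leq\mu_j^2$, the first bracket is at most $-\frac1{16}\mu_j$ and the second is at least $\frac7{16}\mu_j$.

Let $\psi_j=\mu_j^{-3/2}\int_0^t\nu^{5/2}$. By \eqref{eq:separation}, $\psi_j=o(1)$ and $\psi_j'=\nu^{5/2}\mu_j^{-3/2}+o(1)\mu_j$. Since $\rho_j^2/\mu_j\lesssim\mu_j+\nu^{5/2}\mu_j^{-3/2}$, we obtain
\begin{align*}
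(e^{-\psi_j}A_j^2)'&\leq-c\rho_j^2\mu_j^{-1}A_j^2+C\mu_jB_j^2+o(1)\TT^2,\\
(e^{\psi_j}B_j^2)'&\geq c\rho_j^2\mu_j^{-1}B_j^2-o(1)\TT^2 .
\end{align*}
Integrate the first inequality from $0$ and the second from $t_1$. We have $\TT_0^2\lesssim\sum\rho_j^2\mu_j^{-1}(A_j^2+B_j^2)+o(1)\TT^2$. So \eqref{eq:linrad} gives
\begin{equation}\label{eq:AB}
\sup_{[0,t_1]}\big(|A|^2+|B|^2\big)+\int_0^{t_1}\TT^2\lesssim d_0^2+|A(0)|^2+|B(t_1)|^2 .
\end{equation}

To return to the original variables, note that $|k_j'|\lesssim\la_j^{3/4}\TT$ by \eqref{eq:linlocal} and \eqref{eq:linode}. Hence $((w_jk_j)^2)'=o(1)\TT^2$. At $t=0$ we have $w_j|k_j|\lesssim w_j\la_j^{1/4}d_0=o(1)d_0$. So $\sup(w_jk_j)^2=o(1)(d_0^2+\int\TT^2)$. Finally, with $a_{N+1}=0$,
\[
w_ja_j=A_j-w_jk_j,\qquad w_j\dot x_j=B_j-2x_jw_jk_j-x_jw_ja_{j+1}.
\]
Since $w_j=o(1)w_{j+1}$, \eqref{eq:AB} proves the case $\theta=0$.

For $\theta=\frac14$, multiply $A_j$, $B_j$, $k_j$, $\TT$ and $\TT_0$ by $(T-t)^{1/4}$. Inequality \eqref{eq:linrad} survives, with $T^{1/4}d_0$ in place of $d_0$, because it holds for every $t$ and the weight is decreasing. The two brackets decrease by $\frac14\mu_N\leq\frac14\mu_j$ and keep their signs. The rest is unchanged.
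\end{proof}

\section{A tower which comes apart cannot form again}

By \eqref{eq:energy}, a $\delta$-prepared solution remains an $\eps$-tower as long as it exists and $\max_j\ka_j\leq\eps^3$.

\begin{prop}\label{prop:noreturn}
Let $\delta$ be small enough. If $(\bu,T)$ is $\delta$-prepared, $\bu\in\B_N$ and $T_+=T$, then the solution is trapped on $[0,T)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:branch}, it suffices to show that $\max\ka_j$ never reaches $\eps^3$. Suppose that it does, first at time $t_n$, for solutions $u_n$ with $\delta_n\to0$. By scaling we take $T=1$. We write $o_n(1)$ for quantities which tend to zero uniformly as $n\to\infty$.

The energy in $r\leq1-t$ decreases to $NE(Q)$. So the energy in $r\geq1-t$ is $o_n(1)$ for all $t<1$. In particular $\la_N\geq(1-t)^{-1}\geq1$ on $[0,t_n]$.

\step1{Exponential decay in the past.} After passing to a subsequence, there are an index $k\geq2$ and times $t_n'\leq t_n$ such that
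\[
\inf_n\ka_{k-1}(t_n')>0,\qquad\ka_j=o_n(1)\ \text{ on }[0,t_n]\ \text{ for }j\geq k .
\]
Let $\ka=\max_{i<k}\ka_i$. For $j\geq k$, \eqref{eq:energy} gives $m_j/\la_j\lesssim\ka^{1/2}+o_n(1)$. For $i<k$ we have $(\la_k\ka_i)^{3/2}\leq\la_i^{-3/2}m_i^3$ and $m_i\geq\la_k$. Thus \eqref{eq:Y} yields
\[
(\la_k\ka)^{3/2}\lesssim Y\lesssim o_n(1)\la_k^{3/2}+\sum_{i<k}\la_i^{-3/2}m_i^3\leq o_n(1)\la_k^{3/2}+\la_k^{-1}Y' .
\]

Now translate and rescale so that $t_n'=0$ and $\la_k(0)=1$. Let $ds=\la_k\,dt$ with $s(0)=0$, and $\hat Y=\la_k^{-3/2}Y$. Since $|(\log\la_k)_s|\lesssim\eps$, we get $\hat Y_s\geq c\hat Y-o_n(1)$. By \eqref{eq:universal}, $\hat Y\lesssim1$ at $t=-1$, if this time comes after the initial time. Integrating backwards and using \eqref{eq:energy}, we find, with a new $c>0$,
\begin{equation}\label{eq:decay}
|(\log\la_k)_s|\lesssim\|\partial_tu_n\|_{-1}\lesssim e^{cs}+o_n(1)\qquad(s\leq0).
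\end{equation}
So on any bounded interval of negative times we have $\la_k\sim1$ and $|s|\sim|t|$ for large $n$, with constants independent of the interval.

\step2{The limit.} Let $t_-\leq0<t_+$ be the limits of the rescaled initial and blow up times. The $u_n$ are bounded and have bounded energy. So a subsequence converges, locally uniformly in $r>0$, to a weak solution $u_\infty$ of \eqref{eq:WM} there. If $t_-$ is finite, the data of $u_\infty$ at $t_-$ are static. If $t_+$ is finite, $u_\infty$ is constant for $r>t_+-t$. In these cases we continue $u_\infty$ as a static solution.

We obtain a solution on $\R\times(0,\infty)$ of bounded energy. By \eqref{eq:decay}, for some $a>0$,
\[
\|\partial_tu_\infty(t)\|_{-1}\lesssim\min(1,e^{2at}).
\]
The function $u_\infty(0,\cdot)$ contains two bubbles of opposite signs, so it is not monotone. Finite energy static solutions are monotone. Hence $u_\infty$ is not static.

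The equation can be written as
\[
(\partial_t+\partial_r)(\partial_t-\partial_r)(\sqrt r\,u_n)=r^{-3/2}\big(\tfrac14u_n-f(u_n)\big)=O(r^{-3/2}).
\]
Integrate along outgoing rays up to a time close to the blow up time, at which they have left the backward cone. There $(\partial_t-\partial_r)(\sqrt r\,u_n)$ is $O(r^{-1/2})$ plus a term which is $o_n(1)$ in $L^2_{dr}$. In the limit,
\begin{equation}\label{eq:nooutgoing}
|(\partial_t-\partial_r)(\sqrt r\,u_\infty)|\lesssim r^{-1/2}.
\end{equation}

\step3{Unique continuation.} Fix $0<\sigma\leq1$ and let $\phi=\sqrt r\,(u_\infty(t+\sigma,r)-u_\infty(t,r))$. Then $\phi_{tt}-\phi_{rr}=V\phi$ with $|V|\lesssim r^{-2}$. Interpolating between the $L^2$ decay and the energy bound gives $|\phi|\lesssim e^{at}$ for $r\geq1$. In particular $\phi_+=\phi_t+\phi_r$ tends to zero, as a distribution, backwards along incoming rays. Therefore
\[
\phi_+(t,r)=\int_r^\infty(V\phi)(t+r-r',r')\,dr' .
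\]

Fix a large $L$. For $L'>L$ let $\varpi=e^{a(t-\min(r,L'))}$ and $M_{L'}=\sup_{r\geq L}|\phi|/\varpi<\infty$. Then $|\phi_+|\lesssim a^{-1}r^{-2}M_{L'}\varpi$. The weight $\varpi$ is nondecreasing along outgoing rays. Integrating along them from $r=L$ gives
\[
M_{L'}\lesssim e^{aL}+(aL)^{-1}M_{L'} .
\]
Letting $L'\to\infty$, we find that $M=\sup_{r\geq L}|\phi|e^{-a(t-r)}$ is finite.

Consequently $\phi$ has a limit $\phi_\infty(t-r)$ along outgoing rays, and
\[
|\phi-\phi_\infty|\lesssim(ar)^{-1}Me^{a(t-r)} .
\]
By \eqref{eq:nooutgoing} and the bound for $\phi_+$, we have $\phi_t\to0$ along these rays. So $\phi_\infty$ is constant. It tends to zero at $-\infty$, hence it vanishes. Thus $M\lesssim(aL)^{-1}M$, and $\phi=0$ for $r\geq L$. The equation for $\phi$ is also hyperbolic with $r$ as the time variable, so $\phi=0$ for all $r>0$. As $\sigma$ was arbitrary, $u_\infty$ is static. This contradicts Step 2.
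\end{proof}

\section{Construction of the manifold}

Fix a $\delta_0$-prepared pair with $\delta_0\ll\delta^2$. Put $\mathbf e_j=(0,\iota_j\mu_j\varphi_j)$, with the scales of this pair. Let $\bp=(\bu,T)$ range over a small convex neighbourhood of the pair in $\X_L\times\R$, with $L$ large, and set
\[
\bu^c=\bu+\sum_jc_j\mathbf e_j,\qquad c\in\R^N .
\]
Constants denoted $C$ may now depend on the fixed pair.

The value $x(0)$ is an affine function of $c$, with matrix $\partial x_j/\partial c_i$. Its off-diagonal entries are $O(\min(1,\la_j^4/\la_i^4)\,\mu_i/\mu_j)$. By \eqref{eq:separation} the matrix is $\mathrm{Id}+o(1)$, and it remains so after conjugation by the weights $w_j(0)$. If $|x(0)-\mathbf 1|<\frac14$, then $|c|\lesssim1$ and $(\bu^c,T)$ is $\delta$-prepared. Indeed, $K^{1/2}$ changes by $O(\sum\mu_j\la_j^{-1/4})=O(\delta_0^{1/4}T^{-3/4})$.

\begin{prop}\label{prop:graph}
Let $\mathcal Q=\{\bx:|\bx-\mathbf 1|<\frac18\}$.
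\begin{itemize}
\item[(a)] For $0<\sigma\leq T$ and $\bx\in\mathcal Q$, there is exactly one $c=c_\sigma(\bp,\bx)$ for which the solution with data $\bu^c$ is trapped on $[0,T-\sigma]$ and $x(T-\sigma)=\bx$.
\item[(b)] There is exactly one $c=c(\bp)$ for which it is trapped on $[0,T)$. Moreover $|c_\sigma(\bp,\bx)-c(\bp)|\leq C\sigma^{1/4}$.
\item[(c)] The map $\bp\mapsto c(\bp)$ is $C^1$, and $\partial_Tc\neq0$.
\end{itemize}
\end{prop}

\begin{proof}
\step1{Variations.} Vary $\bu$, $T$ and $c$, and compare solutions at equal values of $T-t$. The resulting variation is the solution $h$ of the linearised equation with
\[
h[0]=\dot\bu+\sum_j\dot c_j\mathbf e_j+\dot T\,(u_t,u_{tt})(0).
\]
The middle term does not contribute to $a_j(0)$. Its contribution to $d_0$ is at most $O(\sum|\dot c_j|\mu_j\la_j^{-5/4})=o(1)\sum w_j(0)|\dot c_j|$. In Proposition~\ref{prop:bvp} this is absorbed by the term $\sum w_j|\dot x_j|$ at $t=0$. For a solution trapped on $[0,T-\sigma]$ we obtain
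\begin{gather}
|\dot c|+\sup_{[0,T-\sigma]}\sum_jw_j(|a_j|+|\dot x_j|)\leq C\Big(\|\dot\bp\|+\sum_j(w_j|\dot x_j|)(T-\sigma)\Big),\label{eq:var1}\\
|\dot c|\leq C\sigma^{1/4}\sum_j(w_j|\dot x_j|)(T-\sigma)\qquad\text{if }\dot\bp=0 .\label{eq:var2}
\end{gather}

\step2{Proof of (a).} Fix $\bp$. Let $\mathcal O$ be the set of $(c,t_1)\in\R^N\times[0,T)$ such that the solution is trapped on $[0,t_1]$ and $x(t_1)\in\mathcal Q$. It is relatively open. Consider the map
\[
\mathcal O\longrightarrow\mathcal Q\times[0,T),\qquad(c,t_1)\longmapsto(x(t_1),t_1).
\]
By \eqref{eq:var2}, $\partial_cx(t_1)$ is invertible, so the map is a local homeomorphism.

It is also proper. Indeed, if the images of $(c_n,t_n)$ converge in $\mathcal Q\times[0,T)$, then $|x-\mathbf 1|\leq\frac15$ on $[0,t_n]$ by \eqref{eq:backward}. A subsequence of the $c_n$ converges. By continuous dependence and Lemma~\ref{lem:trap}, the limiting solution is trapped up to and including the limiting time.

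So the map is a covering of a connected space. Its fibres over $t_1=0$ consist of one point. It is therefore a bijection.

\step3{Proof of (b).} By \eqref{eq:var2}, the set $c_\sigma(\bp,\mathcal Q)$ has diameter at most $C\sigma^{1/4}$. By \eqref{eq:backward}, it contains $c_{\sigma'}(\bp,\mathbf 1)$ for all $\sigma'\leq\sigma$. So $c_\sigma(\bp,\mathbf 1)$ converges uniformly in $\bp$ as $\sigma\to0$. As in Step 2, the limit gives a solution trapped on $[0,T)$. Any $c$ with this property has $|x-\mathbf 1|=o(1)$ by Lemma~\ref{lem:trap}. It therefore lies in all the sets $c_\sigma(\bp,\mathcal Q)$, and is unique.

\step4{Proof of (c).} Each $c_\sigma$ is $C^1$ by the implicit function theorem. Write $\bar c_\sigma(\bp)=c_\sigma(\bp,\mathbf 1)$. For $\sigma<\sigma'$ we have $\bar c_\sigma(\bp)=c_{\sigma'}(\bp,\bx(\bp))$, where $\bx(\bp)$ is the value of $x(T-\sigma')$ on the solution given by $\bar c_\sigma(\bp)$.

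Apply \eqref{eq:var1} on $[0,T-\sigma]$, where the final variation vanishes. It shows that $w_j(T-\sigma')\|D\bx_j\|\leq C$. Then \eqref{eq:var2} on $[0,T-\sigma']$ gives
\[
\big\|D\bar c_\sigma(\bp)-(D_\bp c_{\sigma'})(\bp,\bx(\bp))\big\|\leq C(\sigma')^{1/4}.
\]
For fixed $\sigma'$, the subtracted term is a continuous function of $(\bp,\bar c_\sigma(\bp))$. So it converges as $(\sigma,\bp)\to(0,\bp_0)$. Since $\sigma'$ is arbitrary, $D\bar c_\sigma(\bp)$ converges in operator norm as $(\sigma,\bp)\to(0,\bp_0)$. Such a joint limit is continuous in $\bp_0$. Integrating along segments, we see that it is the derivative of $c$.

Suppose that $\partial_Tc=0$ at some point. Letting $\sigma\to0$ in \eqref{eq:var1}, we find that $w_N|a_N|$ is bounded on $[0,T)$ for $h=u_t$. For this $h$ we have $a_N=p_N$. So $|(\la_N^{-3/4})'|\leq C(T-t)^{1/2}$, and $\la_N\geq C^{-1}(T-t)^{-2}$. This contradicts Theorem~\ref{thm:Rates}.
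\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Lemma~\ref{lem:entry}, Proposition~\ref{prop:graph}(b) and Lemma~\ref{lem:trap} produce elements of $\B_N$ with energy arbitrarily close to $NE(Q)$.

\step1{Proof of (i) and (ii).} Let $\bu_*\in\B_N$ and $T_*=T_+(\bu_*)$. Choose $t_0=T_*-\sigma$ by Lemma~\ref{lem:entry}, and use the resulting pair in Proposition~\ref{prop:graph}. For $(\bu,T)$ near $(\bu_*,T_*)$ define
\[
F(\bu,T)=c\big(\Pi_\sigma u[t_0],\,T-t_0\big)\in\R^N .
\]
Up to time $T_*+\sigma$, the original and truncated solutions agree in $r\leq2\sigma$, and so have the same singularity, if any. By Lemma~\ref{lem:trap} and Proposition~\ref{prop:noreturn},
\[
F(\bu,T)=0\quad\Longleftrightarrow\quad\bu\in\B_N\ \text{ and }\ T_+(\bu)=T .
\]
Adding $\sum s_j\mathbf e_j$ to $u[t_0]$ changes $F$ by $-s$. As the flow is a local diffeomorphism, $D_\bu F$ is onto. Also $\partial_TF\neq0$. After a linear change of coordinates in $\R^N$, we may assume that $\partial_TF=(0,\dots,0,1)$ at $(\bu_*,T_*)$. The last equation then determines $T$ as a $C^1$ function of $\bu$, and the other $N-1$ equations have independent differentials. Since $T_+$ is lower semicontinuous, (i) follows on taking $T'$ close to $T_*$ and then $\mathcal U$ small.

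Smooth data which are constant outside a compact set form a dense affine subspace. Near any of its points, $\mathcal M$ has a transversal of dimension $N-1$ spanned by smooth compactly supported pairs. Projecting along it onto $\mathcal M$ proves (ii).

\step2{Proof of (iii).} The truncated solutions have energy less than $(N+1)E(Q)$, which gives the first claim. For the second, let $\bp=(\Pi_\sigma u_*[t_0],T)$ with $T=\sigma$, so that $c(\bp)=0$. Fix $t_1<T$. For $z\in[-\frac1{10},\frac1{10}]^{M-1}$, consider the solution from Proposition~\ref{prop:graph}(a) with
\[
x(t_1)=\mathbf 1+\big(z,\tfrac1{10},0,\dots,0\big).
\]
Continue it past $t_1$ for as long as it exists and $|x_i-1|<\frac14$ for all $i<M$.

We claim that it remains an $\eps$-tower, that the first bound in \eqref{eq:separation} persists for $j<M$, and that $\int_{t_1}^t\mu_M\leq C_1$ for a universal $C_1$. Assume these bounds. Then $T-t$ and $\la_{M+1},\dots,\la_N$ change only by factors $1+o(1)$, and \eqref{eq:Y} gives $Y\lesssim\eps m_M^{3/2}$. So Lemma~\ref{lem:ode} applies to all $j\leq M$. Part (a) improves the bound on $\int\mu_M$ if $C_1$ is large, and with \eqref{eq:ode} it gives $\ka_M\lesssim\delta$. The other bounds improve as in Lemma~\ref{lem:trap}. This proves the claim.

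For $i<M$, let $O_i^\pm$ be the set of $z$ such that $\pm(x_i-1)>\frac1{20}$ at some time $t\geq t_1$ of this interval. These sets are open. The sets $O_i^+$ and $O_i^-$ contain opposite faces of the cube, and they are disjoint by Lemma~\ref{lem:ode}. Apply the Poincar\'e--Miranda theorem to the functions
\[
\operatorname{dist}\big(z,(O_i^+)^c\big)-\operatorname{dist}\big(z,(O_i^-)^c\big).
\]
It gives a $z$ lying in none of these sets. For $M=1$ there is nothing to choose.

The corresponding solution blows up before $T$, with $\la_{M+1}$ bounded. If $\la_M$ were bounded, then by \eqref{eq:ode} so would be $\la_{M-1},\dots,\la_1$. As $1/\la_M$ is Lipschitz, $\la_M\to\infty$. So exactly $M$ bubbles concentrate. By Proposition~\ref{prop:graph}(b), its parameter $c$ tends to $0$ as $t_1\to T$. We add $\sum c_j\mathbf e_j$ to $u_*[t_0]$ and flow back to time $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Two}]
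Keep the preceding notation, with $T'\leq T_*+\sigma/10$. Let $\tilde u$ be the solution with data $\Pi_\sigma u[t_0]$ at time $t_0$.

\step1{An alternative.} If $\tilde u$ were an $\eps$-tower on $[t_0,T')$, then \eqref{eq:universal} would bound $Y$ on $[t_0,T_*]$, uniformly in $\bu$. For $\bu_*$, however, $Y\gtrsim\la_2^{-3/2}\mu_2^3\to\infty$ as $t\to T_*$. So if $\mathcal U$ is small, one of two things happens before $T'$. Either $\tilde u$ blows up as an $\eps$-tower, or $\ka_1$ reaches $\eps^3$ at a first time $t_e$.

Until then $\la_2\geq\sigma^{-1}$, since $|(1/\la_2)'|\lesssim\eps$. Hence $Y\lesssim\eps m_1^{3/2}$ by \eqref{eq:Y}, and Lemma~\ref{lem:ode} applies to $j=1$. As $\mathcal P_1>0$ for $x<-1$, we have $x_1\geq-2$ throughout. By \eqref{eq:ode},
\begin{equation}\label{eq:slow}
\log\frac{\ka_1(t_e)}{\ka_1(t)}\lesssim1+\int_t^{t_e}\la_2\qquad(t\leq t_e).
\end{equation}

\step2{Scattering.} We claim that for small $\delta$, every datum within energy distance $\delta^{1/4}$ of $\tilde u[t_e]$ scatters forward in time. Otherwise take counterexamples with $\delta_n\to0$, normalised by $t_e=0$ and $\la_2(0)=1$. Along a subsequence, $\tilde u_n[0]$ has a weak limit. Let $u_\infty$ be its solution, so that $E(u_\infty)\leq2E(Q)$.

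We may also assume that the Lipschitz functions $1/\la_2$ converge. Let $(t_-,0]$ be the maximal interval on which the limit is defined and positive. Since $\ka_1\to0$ at the initial times, \eqref{eq:slow} shows that either $t_-=-\infty$ or the limit vanishes at $t_-$. On compact subintervals both scales are bounded, again by \eqref{eq:slow}. So the energy in small balls is small, uniformly in $n$. The small data theory and finite speed of propagation then identify the weak limit of $\tilde u_n$ with $u_\infty$ on $(t_-,0]$.

Thus $u_\infty$ either blows up at $t_-$, or satisfies $\sup_r|u_\infty|\geq3$ for all $t\leq0$. In both cases it does not scatter backward. By the results of \cite{CKLS, JL1} quoted in the introduction, $E(u_\infty)=2E(Q)$ and $u_\infty$ scatters forward. Convergence of the energies makes the convergence of $\tilde u_n[0]$ strong. Since scattering is an open condition, we have a contradiction.

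\step3{The two sides.} Shrink $\mathcal U$ so that $\mathcal U\setminus\mathcal M$ has two components. By Steps 1 and 2, it is the disjoint union of two sets: the data in $\B_1$ with $T_+<T'$, and the data for which $\tilde u$ scatters. Both are open, the first by Theorem~\ref{thm:Main} with $N=1$. The first is nonempty by Theorem~\ref{thm:Main}(iii).

To see that the second is nonempty, prescribe $x=(\frac9{10},1)$ at a time close to $T_*$, using Proposition~\ref{prop:graph}. By Lemma~\ref{lem:ode}(b), $x_1\leq\frac{19}{20}$ afterwards, as long as $\tilde u$ is an $\eps$-tower. This excludes two bubble blow up by Lemma~\ref{lem:branch}. It excludes one bubble blow up because, by \eqref{eq:ode}, $\la_1$ stays bounded if $\la_2$ does. So each of the two sets is one component.

If $\tilde u$ scatters, then $T_+(\bu)>T'$ by finite speed of propagation. Suppose finally that $E(\bu_*)<2E(Q)+\delta$. For $\sigma$ and $\mathcal U$ small, both $u$ and $\tilde u$ have energy $O(\delta)$ in $r\geq\sigma/10$ at time $t_0$, and hence in $r\geq2\sigma$ at time $t_e$. They agree for $r\leq2\sigma$. So $u[t_e]$ is within distance $O(\sqrt\delta)$ of $\tilde u[t_e]$, and $u$ scatters by Step 2.
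\end{proof}

\end{document}
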